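\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate,fullpage}
\usepackage{hyperref}

\renewcommand{\AA}{\mathbf{A}}
\newcommand{\CC}{\mathbf{C}}\newcommand{\QQ}{\mathbf{Q}}\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Qp}{\QQ_p}\newcommand{\Zp}{\ZZ_p}\newcommand{\Cp}{\CC_p}
\newcommand{\Ql}{\QQ_\ell}\newcommand{\Zl}{\ZZ_\ell}
\newcommand{\Af}{\AA_{\mathrm f}}\newcommand{\pif}{\pi_{\mathrm f}}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\fl}{\mathfrak l}\newcommand{\fm}{\mathfrak m}\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}\newcommand{\fz}{\mathfrak z}
\newcommand{\cO}{\mathcal O}\newcommand{\hO}{\hat{\mathcal O}}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}\newcommand{\EI}{\mathcal{EI}}
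\newcommand{\sD}{\mathscr D}\newcommand{\sL}{\mathscr L}\newcommand{\sV}{\mathscr V}
\newcommand{\bc}{\mathbf c}\newcommand{\rt}{\mathrm t}\newcommand{\rn}{\mathrm n}
\newcommand{\dd}{\,\mathrm d}\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ih}{Ih}\DeclareMathOperator{\Iw}{Iw}
\DeclareMathOperator{\Nm}{N}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\Kl}{Kl}\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dlog}{dlog}\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[subsection]
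\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Non-vanishing of the Euler system for GU(2,\,1)]
{Non-vanishing and explicit reciprocity for the Euler system for GU(2,\,1)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Loeffler, Skinner and Zerbes attached an Euler system to each ordinary, regular algebraic, essentially conjugate self-dual cuspidal representation of $\GL_3$ over an imaginary quadratic field. We prove that it is non-zero on every component of the Iwasawa algebra, in all weights and for both split and inert primes. This follows from an explicit reciprocity law relating it to critical $L$-values.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview of the results}

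The zero collection satisfies the norm relations of an Euler system. A construction therefore has arithmetic consequences only when its classes are known not to vanish. In this paper we prove this for the Euler system that Loeffler, Skinner and Zerbes \cite{LSZ} built from Picard modular surfaces.

We work under the hypotheses of \cite[Theorem B]{LSZ}. Thus $E$ is an imaginary quadratic field, $p$ is an odd prime unramified in $E$, and $\Pi$ is a regular algebraic, essentially conjugate self-dual, cuspidal representation of $\GL_3/E$, unramified and ordinary above $p$. Its Galois representation $V=V_\fP(\Pi)$ is assumed irreducible. After a twist, the weights of $\Pi$ are $(a+b,b,0)$ and $(a+b,a,0)$ with $a,b\ge0$. The Euler system consists of classes
\[ \bc^\Pi_\fm\in H^1_{\Iw}\left(E[\fm p^\infty],T_\fP(\Pi)^*\right). \]
They depend on local data at a finite set $S\not\ni p$ of bad primes, and on an integer $c>1$ prime to $6pS$. The index $\fm$ is prime to $pc$, and lies in the set $\cR$ of squarefree ideals prime to $S$ having at most one prime factor above each rational prime. Let $\Lambda_\fm$ be the Iwasawa algebra of $\Gal(E[\fm p^\infty]/E)$. For a character $\eta$ of this group, write $\bc_{\fm,\eta}\in H^1(E,V^*\otimes\eta^{-1})$ for the specialisation of $\bc^\Pi_\fm$.

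Pollack--Shah \cite{PS} and Shi \cite{Shi} relate the complex regulators of the underlying motivic classes to $L$-values. This does not settle the question for $\bc_\fm^\Pi$, since the $p$-adic regulator is not known to be injective. Cai--Fan--Lai \cite{CFL} give another approach to the tame norm relations. Manji \cite{Man1,Man2} proves a divisibility in the Iwasawa main conjecture, assuming that $\bc_1^\Pi$ is non-zero on the component in question; his results reach complex $L$-values only through a conjectural reciprocity law. To our knowledge, both the non-vanishing and the reciprocity law have remained open.

\begin{ltheorem}\label{thmA}
The local data at $S$ can be chosen so that the following holds for every $\fm\in\cR$ prime to $pc$. The characters $\eta$ with $\bc_{\fm,\eta}=0$ form a Zariski-closed subset of $\Spec\Lambda_\fm[1/p]$ which contains no irreducible component. In particular, $\bc^\Pi_\fm$ is non-torsion on every component, and generates a free $\Lambda_\fm$-module of rank one.
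\end{ltheorem}

So the non-vanishing hypothesis can be deleted from Manji's theorems. It also follows that the motivic classes of \cite[Theorem 12.3.1(ii)]{LSZ} have non-zero $p$-adic regulator for a Zariski-dense set of twists of each infinity-type allowed there.

We say that a Gr\"ossencharacter $\eta$ has \emph{type} $(r,s)$ if its infinity-type is $(s,r)$ in the sense of \cite[\S12.3]{LSZ}. The Hodge--Tate weights of $V^*\otimes\eta^{-1}$ at the two embeddings of $E$ are then
\[ \{-r,\ a+1-r,\ a+b+2-r\}\qquad\text{and}\qquad\{-s,\ b+1-s,\ a+b+2-s\}. \]
The motivic classes occupy the range $0\le r\le a$, $0\le s\le b$. We consider the two adjacent segments
\begin{equation}\label{eq:range}
 r=a+1,\ \ 0\le s\le b\qquad\text{and}\qquad 0\le r\le a,\ \ s=b+1,
\end{equation}
and put $n=a+b+1-r-s\ge0$. We normalise $L(\Pi\otimes\eta,\sigma)$ as in \cite{LSZ}, so that it is the $L$-function of $V(1)\otimes\eta$. In the range \eqref{eq:range} the value at $\sigma=0$ is critical, and it is central if $n=0$.

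At one embedding of $E$ the middle weight is now $0$. At this embedding, the vectors of $V\otimes\eta\otimes\Cp$ fixed by an open subgroup of the local Galois group form a $\overline\QQ_p$-line, which depends only on $(r,s)$. For $\gamma$ in this line, the corresponding component of the dual exponential is given by
\[ x\cup\gamma=\langle\exp^*x,\gamma\rangle\cdot\log\cyc \]
in the local Galois cohomology of $\Cp$; see \cite[II.1]{Kato93}. Fix an isomorphism $\overline\QQ_p\cong\CC$ inducing $\fP$.

\begin{ltheorem}\label{thmB}
Take the local data of Theorem \ref{thmA}, and let $(r,s)$ satisfy \eqref{eq:range}. The above line has a basis $\gamma_{r,s}$ such that, for all $\fm$ as above and all $\eta$ of type $(r,s)$ and conductor dividing $\fm p^\infty$,
\[
 \langle\exp^*\bc_{\fm,\eta},\gamma_{r,s}\rangle=(c^2-c^{1-n}\zeta_\eta)\cdot\prod_{w\mid\fm p}R_w(\eta)\cdot L^{S\fm}(\Pi\otimes\eta,0).
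\]
Here $\zeta_\eta$ is a root of unity, and $L^{S\fm}$ omits the Euler factors above $S$ and at the primes dividing $\fm$. For $w\mid\fm$ the factor $R_w(\eta)$ is non-zero, and it is $1$ if $\eta$ is unramified at $w$. For $\fp\mid p$ of norm $q$,
\[
 R_\fp(\eta)=\begin{cases}
 (1-q^{-1}\beta_1^{-1})(1-\beta_2)(1-\beta_3)&\text{if $\eta_\fp$ is unramified,}\\
 \alpha_\fp^{-f}\sum_{z\in p^{-f}(\cO_E/\fp^f)^\times}\psi(z)\eta_\fp(z)&\text{if $\eta_\fp$ has conductor $\fp^f$, $f\ge1$.}
 \end{cases}
\]
In this formula $\psi$ is the standard additive character, $\alpha_\fp$ is the unit root of \cite[\S12.1]{LSZ}, and the $\beta_i$ are the Satake parameters of $\Pi_\fp\otimes\eta_\fp$, with $\beta_1=\alpha_\fp\eta(\fp)/q$.
\end{ltheorem}

Theorem \ref{thmB} does not cover the critical twists outside \eqref{eq:range}, and we do not make the period in $\gamma_{r,s}$ explicit.

\subsection{Outline of the paper}

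The proof works directly with Hodge--Tate theory and needs no $p$-adic $L$-function. This is why inert primes cause no extra difficulty.

In \S\ref{sect:ES} we describe $\bc_{\fm,\eta}$ modulo $p^m$ as a pushforward from a modular curve $Y_t$, and evaluate some local zeta integrals. In \S\ref{sect:Eis} we construct a primitive for the Kummer cocycle of the Siegel units, whose moments are holomorphic Eisenstein series. This step is modelled on the proofs of Kato's reciprocity law by Scholl \cite{Scholl} and Colmez \cite{Colmez}. Their methods have recently been used for other Euler systems by Lemma--Ochiai \cite{LO} and by Burungale--Sangiovanni Vincentelli \cite{BSV}.

The vector $\gamma_{r,s}$ comes from a coherent $H^1$, so it has no $q$-expansion. In \S\ref{sect:picard} we represent it by a class supported away from the $\mu$-ordinary locus. The use of supports comes from higher Hida and Coleman theory \cite{LPSZ,BP}, and the map to \'etale cohomology is of the kind studied in \cite{Faltings,RC}. The main observation, in \S\ref{sect:ERL}, is that the pullback of this support to $Y_t$ consists of points whose Hodge--Tate period is congruent modulo $p^t$ to one fixed CM period. There the \'etale cup product is congruent to a coherent one, which is a Gelbart--Piatetski-Shapiro integral.

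To deduce Theorem \ref{thmA} in all weights we need a non-zero central $L$-value on each component. The appendix supplies this.

\section{The Euler system and its local data}\label{sect:ES}

\subsection{Notation}\label{sect:notation}

We use the notation and conventions of \cite[\S\S2, 7, 8]{LSZ}. Thus $\cO=\cO_E=\ZZ[\epsilon]$ with $\epsilon-\bar\epsilon=\delta$, and $G=\operatorname{GU}(2,1)$ acts on a Hermitian space with basis $e_1,e_2,e_3$, where $e_1$ and $e_3$ are isotropic. The subgroup $H=\{(g,z):\det g=z\bar z\}$ acts by $g\in\GL_2$ on $\langle e_1,e_3\rangle$, and by $z$ on $e_2$. The characters $\mu$ and $\nu=\mu\bar\mu$ of $G$ restrict to $\bar z$ and $z\bar z$ on $H$. The stabiliser in $H$ of the row vector $(0,1)$ is $Q_H^0$. We put
\[
 \rt(z)=\diag(z\bar z,\bar z,1),\qquad \rn(x)=\begin{pmatrix}1&\delta x&\epsilon x\bar x\\&1&\bar x\\&&1\end{pmatrix},\qquad u=\rn(1),\qquad\tau=\rt(p),\qquad g_t=u\tau^t,
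\]
so that $\mu(\rt(z))=z$. We write $\Ih$ for the upper-triangular Iwahori subgroup at $p$, and $\cU_p=[\Ih\tau\Ih]$.

Let $F$ be a finite extension of $\Qp$, enlarged whenever necessary, and $\Gamma_F$ its absolute Galois group. The representation $V^{a,b}$ and its dual give local systems $\sV$ and $\sD$ on $Y_G$. We write $\sD^+$ for the maximal admissible lattice, $d$ for its highest-weight vector, and $\sV^+$ for the dual lattice. The character $\nu$ gives the sheaf $\Qp(-1)$, and $V^{1,0}\oplus V^{0,1}$ gives the $H^1$ of the universal abelian threefold. On $Y_H$, row vectors give the Tate module $T$ of the universal elliptic curve. If $\eta$ has type $(r,s)$ and $\eta\circ\mu$ is trivial on the level group, then the map to the component set \cite[\S8.2]{LSZ} identifies the Galois character $\eta^{-1}$ with the sheaf of $\bar\mu^r\mu^s$.

Let $\pi$ be the generic descent of $\Pi$ to $G$; it is essentially tempered. The \emph{$\pi$-part} of an admissible representation of $G(\Af)$ is the direct summand on which almost all spherical Hecke algebras act with the generalised eigenvalues of $\pi$. We shall use the following fact \cite{LR}, \cite[\S12.2]{LSZ}.
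\begin{itemize}
\item[(G)] The $\pi$-part of $H^i_c(Y_{G,\overline\QQ},\sV)$ is zero for $i\ne2$. For $i=2$ it is a semisimple $G(\Af)$-module, with $\pif$-isotypic component $V\otimes\pif$.
\end{itemize}
For $v\in\pif$, the map $\pr_{\Pi,v}$ is the transpose of $x\mapsto x\otimes v$.

\subsection{A tower of modular curves}

For a row vector $x$, put $\lambda(x)=x_1\epsilon+x_2$ and $\bar\lambda(x)=x_1\bar\epsilon+x_2$. Let $\mathbf T\subset H$ be the stabiliser of the line through $ue_3={}^t(\epsilon,1,1)$. It consists of the $h=(g,z)$ with $\lambda(xh)=z\lambda(x)$, so $z$ identifies it with $\operatorname{Res}_{E/\QQ}\mathbf G_m$. For $h\in\mathbf T$ the matrix $u^{-1}hu$ is lower-triangular, with diagonal $(z,\bar z,z)$.

Fix $\fm$, an integer $k\ge1$, and a character $\eta$ of type $(r,s)$ and conductor dividing $\fm p^k$. Let $\Sigma=(0,1)+p^k\Zp^2$, and for $t\ge k$ define
\[ H_\circ=\{h\in H(\Zp):\Sigma h=\Sigma,\ z\equiv1\bmod p^k\},\qquad H_t=H_\circ\cap g_t\Ih g_t^{-1}. \]

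\begin{lemma}\label{lem:Ht}
\begin{enumerate}[(a)]
\item $H_t$ acts transitively on $\Sigma$. The stabiliser of $(0,1)$ modulo $p^{2t}$ is the group $V_{p,t}$ of \cite[\S10.1]{LSZ}.
\item The index of $Q_H^0\cap H_t$ in $Q^0_H(\Zp)$ is $p^{4t}\prod_{\fp\mid p}(1-\Nm\fp^{-1})$.
\item For $h\in H_t$, the matrix $g_t^{-1}hg_t$ is upper-triangular modulo $p^t$, with diagonal $(z,\bar z,z)$. Moreover $\lambda(xh)\equiv z\lambda(x)$ and $\bar\lambda(xh)\equiv\bar z\bar\lambda(x)$ modulo $p^t$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\mathbf T\cap H_\circ$ lies in $H_t$ and acts simply transitively on $\Sigma$. So $H_t=(Q_H^0\cap H_t)(\mathbf T\cap H_\circ)$. Let $h\in Q_H^0$ have upper right entry $y$. Then $u^{-1}hu$ is upper-triangular, with entries $\delta z(\bar z-1)$, $z-1$ and $y+\epsilon z\bar z-\delta z-\bar\epsilon$ in positions $(1,2)$, $(2,3)$ and $(1,3)$. Hence $h\in H_t$ if and only if $z\equiv1\bmod p^t$ and the last entry vanishes modulo $p^{2t}$. This proves (b). It also shows that $Q_H^0\cap H_t$ is trivial modulo $p^t$, which gives (c).

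The same computation shows that an element of $H_t$ fixing $(0,1)$ modulo $p^{2t}$ has $z\equiv1\bmod p^t$. Its conjugate by $g_t$ then lies in the group $K_{G_p}(p^t)$ of \emph{loc.\ cit.}, which completes the proof of (a).
\end{proof}

\subsection{Zeta-integral computations}\label{sect:zeta}

For $W$ in the $\psi$-Whittaker model of $\pi_\ell$, and a Schwartz function $\phi$ on $\Ql^2$, let
\begin{equation}\label{eq:zeta}
 \fz_\ell(W,\phi)=\int_{N_H\backslash H(\Ql)}W(h)\eta(\mu(h))\phi((0,1)h)|\nu(h)|^\sigma\dd h
 =\int_{\Ql^2}\phi(x)\eta(\mu(h_x))Z(h_xW)\dd x.
\end{equation}
Here $Z(W)=\int_{(E\otimes\Ql)^\times}W(\rt(z))\eta(z)|z\bar z|^{\sigma-1}\dd^\times z$, and $h_x$ is any element with $(0,1)h_x=x$ and $|\nu(h_x)|=1$. The measures give volume $1$ to $H(\Zl)$, to the primitive vectors and to the units. For unramified data, $\fz_\ell=\prod_{w\mid\ell}L(\Pi_w\otimes\eta_w,\sigma)$; see \cite[\S6.2]{LSZ}.

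\subsubsection*{The primes in $S$} Take $W$ with $W(1)=1$. Integrating $\rn(x)W$ against a Schwartz function of $x$ multiplies $W(\rt(z))$ by the Fourier transform of that function. So there is a $W_\ell$ such that $W_\ell(\rt(z))$ is the characteristic function of an open subgroup of the units. Let $\phi_\ell$ be the characteristic function of a small neighbourhood of $(0,1)$. As $\eta$ is unramified at $\ell$, the integral $\fz_\ell(W_\ell,\phi_\ell)$ is a positive constant, independent of $\sigma$ and $\eta$.

These are the local data of Theorems \ref{thmA} and \ref{thmB}. We take $\delta_S=\phi_S\otimes\ch(K_{G,S})$, with $K_{G,S}$ small and $\phi_S$ scaled to make $\delta_S$ integral. The vector $v\in\pif$ has components $W_\ell$ at $S$, and is the normalised spherical vector $W_0$ outside $Sp$. As in \cite[\S12.3]{LSZ}, its component $W_p$ spans the line in $\pi_p^{\Ih}$ where $\cU_p=\alpha_p=\prod_\fp\alpha_\fp$.

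\subsubsection*{The primes dividing $\fm$} Let $w\mid\fm$ lie above $\ell$, and have norm $q$. The datum of \cite[\S5.2]{LSZ} amounts to the pair
\[ W_\ell=(1-\rn(a_w))W_0,\qquad \phi_\ell=\tfrac{q-1}{q}\ell^2(\ell^2-1)\ch\left((0,1)+\ell^2\Zl^2\right). \]
Here $a_w$ has valuation $-1$ at $w$, and positive valuation at $\bar w$ if $\ell$ splits. Let $v_\fm$ be $v$ with these components inserted.

\begin{lemma}\label{lem:tame}
We have $\fz_\ell(W_\ell,\phi_\ell)=R_w(\eta)\prod_{w'\mid\ell,\,w'\ne w}L(\Pi_{w'}\otimes\eta_{w'},\sigma)$. The constant $R_w(\eta)$ is non-zero, and equals $1$ if $\eta_w$ is unramified.
\end{lemma}

\begin{proof}
For $x$ in the support of $\phi_\ell$, we can choose $h_x$ fixing $\rn(a_w)W_0$. If $\ell$ splits, take $h_x\equiv1\bmod\ell^2$. If $\ell$ is inert, take $h_x\in\rt(a_w)\mathbf T(\Zl)\rt(a_w)^{-1}$; then $\mu(h_x)=a_w\bar a_wx_1\bar\epsilon+x_2$. So
\[ \fz_\ell=\tfrac{q-1}q\left(Z(W_0)-J\cdot Z(\rn(a_w)W_0)\right), \]
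where $J=1$ in the split case and $J=\ell^{-1}\sum_{y\bmod\ell}\eta_w(1+y\bar\epsilon)$ in the inert case. As in \cite[\S6.4]{LSZ}, only those $z$ which are units at $w$ contribute. This gives the formula, with
\[ R_w(\eta)=\tfrac{q-1}q\int_{\cO_w^\times}(1-J\psi(a_wz))\eta_w(z)\dd^\times z. \]
This is $1$ if $\eta_w$ is unramified. Otherwise it is a non-zero multiple of $J$. In the inert case, Fourier expansion of the line $1+\mathbf F_\ell\bar\epsilon$ writes $\ell^2J$ as a product of Gauss sums for $\mathbf F_{\ell^2}$ and $\mathbf F_\ell$, so $J\ne0$.
\end{proof}

\subsubsection*{The prime $p$} The representation $\pi_p$ is essentially tempered and unramified, so it is a full principal series for every ordering of its parameters (see \cite{Keys} for inert $p$). For a suitable ordering, $W_p$ is the Jacquet integral of the Iwahori-fixed vector supported on the big cell. So $W_p(1)\ne0$, and we normalise it to be $1$.

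\begin{lemma}\label{lem:wild}
For $t\ge k$ we have
\[ \alpha_p^{-t}\vol(H_t)^{-1}\fz_p(g_tW_p,\ch\Sigma)=\prod_{\fp\mid p}R_\fp(\eta|\cdot|^\sigma)L(\Pi_\fp\otimes\eta_\fp,\sigma). \]
\end{lemma}

\begin{proof}
The vector $W_p$ has eigenvalue $\alpha_\fp$ under $[\Ih\rt(\varpi_\fp)\Ih]$, which is a union of $q^2$ cosets. So $W_p(\rt(z))=\prod_\fp(\alpha_\fp/q^2)^{v_\fp(z)}$ for integral $z$, and it is $0$ otherwise. In \eqref{eq:zeta} we may take $h_x\in H_t$. We have $(g_tW_p)(\rt(z))=\psi(z)W_p(\rt(p^tz))$, so by Lemma \ref{lem:Ht}(b) the left side is
\[ \prod_{\fp\mid p}(1-q^{-1})\int_{v_\fp(z)\ge-t}\psi(z)\eta_\fp(z)(\alpha_\fp/q)^{v_\fp(z)}|z|_\fp^\sigma\dd^\times z. \]
If $\eta_\fp$ is unramified, the factor at $\fp$ is $(1-q^{\sigma-1}\beta_1^{-1})/(1-\beta_1q^{-\sigma})$. Otherwise only $v_\fp(z)=-f$ contributes, and we get the Gauss sum.
\end{proof}

\subsection{The classes modulo $p^m$}

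Let $\phi^p=\prod_{\ell\ne p}\phi_\ell$ and $\phi=\phi^p\otimes\ch\Sigma$. Choose a neat level $K^p\subset G(\Af^p)$ fixing $v_\fm$ and $\eta\circ\mu$, and an open subgroup $H^p\subset K^p\cap H$ fixing $\phi^p$. Put
\[ Y=Y_G(K^p\Ih),\qquad Y_\circ=Y_H(H^pH_\circ),\qquad Y_t=Y_H(H^pH_t). \]
Let $\iota_t:Y_t\to Y$ be the natural map followed by translation by $g_t$.

Let ${}_c\vartheta$ be Kato's theta function \cite[\S1]{Kato04}. The Siegel unit ${}_cg_{\phi'}$ is additive in the Schwartz function $\phi'$. For $\phi'=\ch(x+M\hat\ZZ^2)$, it is the value of ${}_c\vartheta$ at the torsion point $x/M$. For $x\in\Sigma$ and $j\ge k$, put $\phi_{x,j}=\phi^p\otimes\ch(x+p^j\Zp^2)$.

Let $\cT\to Y_\circ$ parametrise families $\varrho=(\varrho_{x,j})$, where $\varrho_{x,j}$ is a compatible system of $p$-power roots of ${}_cg_{\phi_{x,j}}$, and $\varrho_{x,j}=\prod_{y\equiv x\,(p^j)}\varrho_{y,j+1}$. This is a torsor under the sheaf of $\Zp(1)$-valued measures on $\Sigma\subset T$. An equivariant function $f$ from $\Sigma$ to a sheaf $\mathscr F$ pushes it out to a class $\EI(f)\in H^1(\mathscr F(1))$.

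For $t\ge m$, let $\sL$ be the $\cO_F/p^m$-local system on $Y_t$ given by the character $z^{r-a}\bar z^{s-b}$. By Lemma \ref{lem:Ht}(c), the vector $d$ embeds $\sL$ in $(\iota_t^*\sD^+\otimes\eta^{-1})/p^m$. By the same lemma, $f_0=\lambda^{a-r}\bar\lambda^{b-s}$ is an equivariant function $\Sigma\to\sL$.

\begin{proposition}\label{prop:class}
We have $\bc_{\fm,\eta}=\vol(H^p)\pr_{\Pi,v_\fm}(\mathbf z)$, for a class $\mathbf z\in H^3(Y,\sD^+(2)\otimes\eta^{-1})$ such that, for each $m$ and all large $t$,
\[ \mathbf z\equiv(\cU_p')^{-t}e_p'\,\iota_{t,*}\left(\EI(f_0)\otimes d\right)\bmod p^m. \]
Here $\cU'_p$ is the transpose of $\cU_p$, and $e'_p$ is its ordinary projector.
\end{proposition}

\begin{proof}
The construction of \cite{LSZ} is equivariant away from $p$, and $\mu(\rn(a_w))=1$. So we may move the translations at $\fm$ onto $v$, and use the datum $\phi^p\otimes\ch(K^p)$. This produces the factor $\vol(H^p)$.

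By \cite[\S\S10.2, 11.2, 11.3]{LSZ}, the $t$-th layer of the Iwasawa class is obtained modulo $p^t$ as follows. Take the Kummer class of ${}_cg_{\phi_{(0,1),2t}}$ on $Y_H(H^pV_{p,t})$, tensor it with $d$, push it forward to $Y\times E[\fm p^t]$, and apply $(\cU'_p)^{-t}e_p'$. The map to $\Spec E[\fm p^t]$ is here the component map of $Y_H$, because the Frobenius factor in \emph{loc.\ cit.}\ cancels the translation by $\mu(\tau^t)=p^t$.

To specialise at $\eta$, we tensor with the basis of $\eta^{-1}/p^m$ over $E[\fm p^t]$ and corestrict to $E$. Now factor the pushforward through $Y_t$. By Lemma \ref{lem:Ht}(a), the curve $Y_H(H^pV_{p,t})$ is the cover of $Y_t$ with fibre $\Sigma/p^{2t}$. The trace to $Y_t$ is therefore $\EI(f)$, for the unique equivariant $f$ with $f(0,1)=1$. This function is $f_0$.
\end{proof}

\section{Siegel units and the Hodge--Tate sequence}\label{sect:Eis}

\subsection{Preliminaries}

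From now on we regard all varieties as adic spaces over $F$. Let $\upsilon$ be the projection from the pro-\'etale site to the \'etale site. We often omit $\otimes\,\hO$ from the notation for a vector bundle. We use the following results.

\begin{itemize}
\item[(P1)] On a smooth space we have $\upsilon_*\hO=\cO$, $R^1\upsilon_*\hO=\cO\cdot\log\cyc$, $\upsilon_*\hO(1)=0$ and $R^1\upsilon_*\hO(1)\cong\Omega^1$. The last isomorphism sends the Kummer class of a unit $g$ to $\dlog g$. See \cite[Proposition 6.16, Corollary 6.19]{Sch} and \cite[Lemma 3.24]{Survey}.

\item[(P2)] On a modular curve the Hodge--Tate sequence can be written
\begin{equation}\label{eq:HT}
 0\to\hO(1)\to T\otimes\omega\otimes\hO\xrightarrow{\ \HT\ }\omega^2\otimes\hO\to0.
\end{equation}
Its connecting map $\omega^2\to\Omega^1$ is the Kodaira--Spencer isomorphism, up to sign. See \cite{Faltings} and \cite[Theorem 4.2.2]{Pan}. We write $\theta_H$ for the class of \eqref{eq:HT}.

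\item[(P3)] Let $j:X\hookrightarrow\bar X$ be a compactification, and $\mathscr F$ an $\cO_F/p^m$-local system on $X$. Consider the map from the algebraic \'etale cohomology group $H^i_c(X,\mathscr F\otimes\cO_{\bar F})$ to $H^i(\bar X,j_!\mathscr F\otimes\cO^+)$. Its kernel and cokernel are killed by a power of $p$ depending only on $i$. This is \cite[Theorem 3.13]{Survey}, followed by Galois cohomology.
\end{itemize}

Passing to the limit and inverting $p$ in (P3), we obtain groups $H^i_c(X,\mathscr F\otimes\hO)$. They are the Galois cohomology of $R\Gamma_c(X_{\bar F},\mathscr F)\otimes\Cp$, so they are finite-dimensional over $F$. A class with support in a closed subset $Z\subset\bar X$ which misses the boundary defines an element of $H^i_c$.

If $X$ is a modular curve, the composite
\begin{equation}\label{eq:trace}
 H^1_Z(X,\omega^2)\xrightarrow{\ \theta_H\ }H^2_c(X,\hO(1))\xrightarrow{\ \tr\ }F
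\end{equation}
is the trace of Serre duality on $\bar X$, up to a universal sign. Indeed, by (P1) and (P2) it factors through the natural map $H^1(\bar X,\Omega^1)\to H^2(\bar X,\hO(1))$, which respects first Chern classes.

\subsection{Eisenstein series}

Let $\phi'$ be a Schwartz function on $\Af^2$ with $\phi'(0)=0$, and $\hat\phi'$ its Fourier transform in the second variable. For $i\ge1$ there is a holomorphic Eisenstein series of weight $i$ with expansion
\[ \cE_i(\phi')=\text{constant}-\sum_{y,w\in\QQ,\ yw>0}\sgn(y)\,y^{i-1}\hat\phi'(y,w)q^{yw}; \]
see \cite[\S3]{Kato04} and \cite[\S7]{LPSZ}. Put ${}_c\cE_i(\phi')=c^2\cE_i(\phi')-c^{2-i}\cE_i(\phi'(c^{-1}\,\cdot))$, where $c^{-1}$ acts at the primes not dividing $c$. The product formula for ${}_c\vartheta$ gives, for $\phi'=\ch(x+M\hat\ZZ^2)$,
\begin{equation}\label{eq:E12}
 M^{-1}(\dlog{}_c\vartheta)(x/M)={}_c\cE_1(\phi'),\qquad\dlog{}_cg_{\phi'}={}_c\cE_2(\phi').
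\end{equation}
In the first formula the derivative is taken along the fibres of the universal elliptic curve $\cA$.

\subsection{A congruence for Kummer classes}

By (P1) and (P2) we have $\upsilon_*(T\otimes\omega\otimes\hO)=0$, and the Kummer class of any unit $g$ dies in $R^1\upsilon_*(T\otimes\omega\otimes\hO)$. So there is a unique $\Zp(1)$-equivariant map $\mathsf e$ from the torsor of $p$-power roots of $g$ to $T\otimes\omega\otimes\hO$. It takes products to sums, and $\HT\circ\,\mathsf e=\pm\dlog g$. We fix the sign of the first map of \eqref{eq:HT} so that the next lemma holds as written.

\begin{lemma}\label{lem:theta}
Over any quasi-compact open of $Y_\circ$, the sections
\[ p^j\,{}_c\cE_1(\phi_{x,j})\qquad\text{and}\qquad\mathsf r_{x,j}=\mathsf e(\varrho_{x,j})-x\otimes{}_c\cE_1(\phi_{x,j}) \]
are bounded uniformly in $\varrho$, $x\in\Sigma$ and $j$.
\end{lemma}

\begin{proof}
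On the surface $\cA$, the long exact sequence of \eqref{eq:HT} gives $\upsilon_*(T\otimes\omega\otimes\hO)=0$ and an exact sequence
\[ 0\to\Omega^1_{\cA/Y_\circ}\to R^1\upsilon_*(T\otimes\omega\otimes\hO)\to\omega^2\cdot\log\cyc. \]
Let $\cK=\varprojlim_{[p]}\cA$, a $T$-torsor over $\cA$. The image of its class in $H^0(\cA,\omega)\log\cyc$ is constant along the fibres and vanishes on the zero section, so it is zero. The class of $\cK$ is therefore a section of $\Omega^1_{\cA/Y_\circ}\otimes\omega^{-1}=\cO$. This section is $\pm1$, by the definition of the Hodge--Tate sequence of a fibre.

Let $\cK'$ be the Kummer torsor of ${}_c\vartheta$ on $\cA-\cA[c]$. We have shown that $\cK'$ and $\cK\otimes\dlog{}_c\vartheta$ induce locally isomorphic torsors under $T\otimes\omega\otimes\hO$. The local isomorphisms are unique, so they glue. Thus there is a map $\mathsf r:\cK'\times\cK\to T\otimes\omega\otimes\hO$ with
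\[ \mathsf r(\zeta+\kappa',y+\kappa)=\mathsf r(\kappa',\kappa)+\zeta-y\otimes\dlog{}_c\vartheta\qquad(\zeta\in\Zp(1),\ y\in T). \]
Pull this back along a torsion section $x/M$. The fibre of $\cK$ there is the coset $x_p/M+T\subset T\otimes\Qp$. The sum $\mathsf r(\kappa',\kappa)+\kappa\otimes\dlog{}_c\vartheta$ is independent of $\kappa$, so by uniqueness it equals $\mathsf e(\kappa')$. Now $\phi_{x,j}$ is a combination of characteristic functions of cosets, with coefficients and number of terms independent of $x$ and $j$. By \eqref{eq:E12}, it remains to bound $\mathsf r$ and $\dlog{}_c\vartheta$ at all torsion points outside $\cA[c]$.

Over a quasi-compact base, the logarithm shows that $\cA$ has a torsion-free open subgroup $\mathcal B$. All the points in question lie in the complement of $\cA[c]+\mathcal B$. This complement is quasi-compact, so both sections are bounded over it.
\end{proof}

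\subsection{A primitive for the Eisenstein class}

An \emph{analytic function} on $\Sigma$ means a power series in $p^{-k}(x-(0,1))$, whose coefficients are sections of $\hO$ tending to $0$. We use the Gauss norm. Pairing $\mathrm df$ with the first map of \eqref{eq:HT} gives a function $\partial f$ with values in $\omega(-1)$. It is the derivative of $f$ along the kernel of $\HT:T\otimes\hO\to\omega$.

\begin{proposition}\label{prop:primitive}
To each section $\varrho$ of $\cT$ one can attach a linear map $\Psi_\varrho$ from analytic functions on $\Sigma\subset T$ to $\omega\otimes\hO$, independent of any trivialisation of $T$, such that:
\begin{enumerate}[(a)]
\item $\Psi_\varrho$ is bounded over each quasi-compact open of $Y_\circ$, uniformly in $\varrho$;
\item $\Psi_{\beta+\varrho}(f)=\Psi_\varrho(f)+\int_\Sigma\partial f\dd\beta$ for each $\Zp(1)$-valued measure $\beta$;
\item $\Psi_\varrho(\HT^n)=\pm\,{}_c\cE_{n+1}(\phi)$ for $n\ge0$, with a sign depending only on $n$.
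\end{enumerate}
\end{proposition}

\begin{proof}
Define $\Psi_\varrho$ first on locally affine functions. On the coset $x+p^jT$, give the constant function $1$ the integral ${}_c\cE_1(\phi_{x,j})$, and give the identity function the integral $\mathsf e(\varrho_{x,j})$. Both are additive in the coset. For analytic $f$, integrate the first-order Taylor approximations:
\begin{equation}\label{eq:riemann}
 \Psi_\varrho(f)=\lim_{j\to\infty}\sum_{x\in\Sigma/p^j}\left(f(x)\,{}_c\cE_1(\phi_{x,j})+\mathrm df_x(\mathsf r_{x,j})\right).
\end{equation}
Suppose $y\equiv x\bmod p^j$. The Taylor approximations at $x$ and $y$ differ by an affine function with gradient $O(|p^j|)$, and with value $O(|p^{2j}|)$ at $y$. By Lemma \ref{lem:theta}, changing the representatives or replacing $j$ by $j+1$ therefore changes the sum by $O(|p^j|)$. This proves convergence and (a). Replacing $\varrho$ by $\beta+\varrho$ adds $\beta(x+p^jT)$ to $\mathsf r_{x,j}$, which gives (b).

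Since $\partial(\HT^n)=0$, the element $\Psi_\varrho(\HT^n)$ is independent of $\varrho$. By (P1) it is an analytic section of $\omega^{n+1}$ on $Y_\circ$. We compute it on the Tate curve, where $\HT(x)=\varsigma x_1$ with $\varsigma=\pm1$. By \eqref{eq:E12},
\[ \HT(\mathsf r_{x,j})=\varsigma\left({}_c\cE_2(\phi_{x,j})-x_1\,{}_c\cE_1(\phi_{x,j})\right), \]
the relative sign being forced by boundedness. Consider the terms with the factor $c^2$. A pair $(y,w)$ contributes to the $x$-th summand of \eqref{eq:riemann} only if $y\equiv x_1\bmod p^j$. It then occurs with the weight
\[ x_1^n+nx_1^{n-1}(y-x_1)\equiv y^n\bmod p^{2j}. \]
As $p^j\hat\phi_{x,j}$ is bounded, the non-constant terms converge to those of $\varsigma^nc^2\cE_{n+1}(\phi)$. The remaining terms have $y\equiv cx_1$, and their weight is congruent to $c(y/c)^n$.

So $\Psi_\varrho(\HT^n)-\varsigma^n{}_c\cE_{n+1}(\phi)$ has constant $q$-expansion. Translating $\phi$ gives the same conclusion at every cusp. The difference thus extends to an algebraic modular form of positive weight with constant $q$-expansions, and so it is zero.
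\end{proof}

\section{Hodge--Tate classes on the Picard surface}\label{sect:picard}

We treat the first segment of \eqref{eq:range}. So $r=a+1$, $n=b-s$ and $f_0=\lambda^{-1}\bar\lambda^n$. Conjugating all coefficients exchanges $(a,r)$ with $(b,s)$, and gives the other segment.

The Hodge--Tate subbundle of the $H^1$ of the universal abelian threefold \cite[\S2.2]{CS} has ranks $1$ and $2$ in the two summands $V^{1,0}$ and $V^{0,1}$, in some order. We embed the reflex field $E$ in $F$ so that it meets $V^{1,0}\otimes\hO$ in a line $\xi$, with quotient $Q$. Then $\xi$ and $Q(1)$ are automorphic vector bundles. At infinite level we write $(\xi_1:\xi_2:\xi_3)$ for the coordinates of $\xi$. On $Y_H$ we have $\xi=\omega^{-1}\subset\langle e_1,e_3\rangle$. So $\bar\mu$ has Hodge--Tate weight $-1$, and $\eta$ has weight $a+1$.

\subsection{An extension of algebraic representations}

Identify $G_F$ with $\GL_3\times\mathbf G_m$. Let $P$ be the stabiliser of $\langle e_2\rangle$, and $\mathfrak u$ the Lie algebra of its unipotent radical. We also write $\xi$ and $Q$ for the $P$-modules $\langle e_2\rangle$ and $V^{1,0}/\langle e_2\rangle$. Put $N=a+b+1$. By Kostant's theorem,
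\[ \mathsf W:=H^1(\mathfrak u,V^{a,b})\cong\xi^{-1}\otimes\Sym^NQ\otimes(\det Q)^{-b}\otimes\nu^b. \]
The identity map of $\mathsf W$ defines a class $\theta\in\Ext^1_P(\mathsf W,V^{a,b})$.

Let $P'$ be the upper-triangular subgroup of $P$. The vector $d$ defines the projection of $V^{a,b}$ onto its lowest-weight quotient. Let $d'$ be the projection of $\mathsf W$ given by the coefficient of $e_3^N$. Both are $P'$-equivariant. Let $\theta_0$ be the class of the extension of $P'$-modules
\[ 0\to\xi\to V^{1,0}/\langle e_1\rangle\to V^{1,0}/\langle e_1,e_2\rangle\to0. \]

\begin{lemma}\label{lem:kostant}
On $P'$ we have $d\circ\theta=\kappa_0\cdot\theta_0\otimes d'$, for some constant $\kappa_0\ne0$.
\end{lemma}

\begin{proof}
Let $M=\Hom(\mathsf W,d(V^{a,b}))$. The unipotent radical of $P'$ is abelian, with root spaces $\mathfrak n_{13}$ and $\mathfrak n_{23}$. Both classes lie in the torus invariants of $H^1(\mathfrak n_{13}\oplus\mathfrak n_{23},M)$. The cocharacter $\diag(1,x,1)$ has weight $1$ on $M$ and on $\mathfrak n_{23}$, and weight $0$ on $\mathfrak n_{13}$. Hence these invariants lie in $\mathfrak n_{23}^\vee\otimes M^{\mathfrak n_{13}}$. This is a line, spanned by $\theta_0\otimes d'$.

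Now order the basis as $(e_2,e_3,e_1)$, and let $v_+\in V^{a,b}$ be a highest-weight vector for this ordering. Kostant's cocycle is $\mathfrak n_{23}^\vee\otimes(2\,3)v_+$. The vector $(2\,3)v_+$ is a lowest-weight vector for the standard ordering, so $d$ does not kill it. Thus $\kappa_0\ne0$.
\end{proof}

We give $\mathsf W$ the lattice spanned by monomials. After multiplying $\theta$ by a power of $p$, we may assume that it is an extension of lattices, and that the lemma holds over $\cO_F$.

The frames of $V^{1,0}\otimes\hO^+$ whose second vector spans $\xi$, together with a basis of $\nu$, form a $P(\hO^+)$-torsor. It turns $\mathsf W(a+1)$ into a lattice $\cW^+\subset\cW\otimes\hO$. Here $\cW$ is an automorphic vector bundle, namely the middle term of the dual BGG complex of $V^{a,b}$. So $\theta$ becomes an extension of $\cW^+$ by $\sV^+(a+1)\otimes\hO^+$, which is $G(\Af)$-equivariant after inverting $p$.

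\subsection{Classes with support}

Let $X$ be the smooth toroidal compactification of $Y_G(K)$, with boundary $D$. The generic discrete series $\pi_\infty$ has coherent cohomology in degree $1$ with coefficients in $\cW$. By \cite{Harris}, we get an embedding $\pif\hookrightarrow\varinjlim_KH^1(X,\cW(-D))$, which we fix.

Call a quasi-compact open $U\subset Y_G(K)$ \emph{small} if all its points have good reduction, of $p$-rank at most $1$. Call a closed subset $Z\subset X$ small if it has quasi-compact complement and lies in a small open. Both notions are stable under Hecke correspondences.

\begin{lemma}\label{lem:support}
\begin{enumerate}[(a)]
\item If $K_p\subset G(\Zp)$, then $H^1_Z(X,\cW)\to H^1(X,\cW(-D))$ is surjective for some small $Z$.
\item If $U$ is small, there is a $j$ such that $|p^j\xi_1|\le\max(|\xi_2|,|\xi_3|)$ above $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) At hyperspecial level, the locus in the special fibre where the $p$-rank is at most $1$ is the complement of the $\mu$-ordinary locus. It is proper, since the boundary has toric rank $2$. By \cite[Theorem 1.1]{GN}, it is the zero locus of a Hasse invariant on the minimal compactification. A power of this invariant lifts to a section $\mathrm{Ha}$ of an ample line bundle in characteristic $0$.

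At level $K$, the set $Z=\{|\mathrm{Ha}|<|p|\}$ is small. Its complement is the preimage of an affinoid in the minimal compactification. The sheaf $\cW(-D)$ has no higher direct images there: each component of $D$ is an elliptic curve with ample conormal bundle, on which $\cW$ is a successive extension of line bundles of degree $0$. So $H^1(X-Z,\cW(-D))=0$.

(b) By quasi-compactness it is enough to show that $\xi\ne\langle e_1\rangle$ at each point. Suppose that $\xi=\langle e_1\rangle$ for an abelian variety $A$. The Hodge--Tate subspace is Lagrangian and $e_1$ is isotropic, so this subspace contains the plane $(E\otimes\Qp)e_1\subset H^1(A,\Qp)$. A lattice in this plane consists of homomorphisms $A[p^\infty]\to\mu_{p^\infty}$ with zero derivative. These factor through the \'etale quotient, so the $p$-rank is at least $2$.
\end{proof}

\begin{proposition}\label{prop:lift}
There is a vector $\gamma_\Pi\in(V\otimes\Cp(a+1))^{\Gamma_F}$, independent of $\fm$ and $\eta$, with the following property. There are small sets $Z\subset U\subset Y$ and a class $\tilde v\in H^1_Z(Y,\cW)$ such that:
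\begin{enumerate}[(i)]
\item $\tilde v$ maps to $v_\fm$ in $H^1(X,\cW(-D))$;
\item $\theta\cup\tilde v$ lies in the $\pi$-part of $H^2_c(Y,\sV(a+1)\otimes\hO)$, and equals $\gamma_\Pi\otimes v_\fm$;
\item $|\xi_1|\le\max(|\xi_2|,|\xi_3|)$ above $U$.
\end{enumerate}
\end{proposition}

\begin{proof}
The $G(\Af)$-module $\varinjlim_{K,Z}H^1_Z(Y_G(K),\cW)$ maps to both $\varinjlim H^1(X,\cW(-D))$ and $\varinjlim H^2_c(\sV(a+1)\otimes\hO)$. Its image in the product is admissible; let $M$ be the $\pi$-part of this image. By Lemma \ref{lem:support}(a), the projection of $M$ to the first factor contains $\pif$.

By (G), the $\pi$-part of the second factor is the module of $\Gamma_F$-invariants in the geometric $\pi$-part tensored with $\Cp(a+1)$. In particular it is semisimple. So the preimage of $\pif$ in $M$ is semisimple, and its projection to $\pif$ has a section. By (G) and Schur's lemma, the second component of this section is $v'\mapsto\gamma_\Pi\otimes v'$ for some $\gamma_\Pi$. Taking invariants under the level group gives a class $\tilde v$ satisfying (i) and (ii).

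Choose $j$ as in Lemma \ref{lem:support}(b), and replace $\tilde v$ by $\alpha_p^{-j}\cU_p^j\tilde v$. This preserves (i) and (ii). Replace $Z$ and $U$ by their images under the correspondence. At a point above the new $U$, there is a $g\in N_G(\Zp)$ such that $\tau^{-j}g^{-1}\xi$ satisfies the inequality of Lemma \ref{lem:support}(b). Then $g^{-1}\xi$ satisfies (iii), and hence so does $\xi$.
\end{proof}

We shall see in \S\ref{sect:proofs} that $\gamma_\Pi\ne0$.

\section{The reciprocity law}\label{sect:ERL}

\subsection{From \'etale to coherent cup products}

Choose a unit $\Omega_p\in\Cp$ spanning $(\eta\otimes\Cp(-a-1))^{\Gamma_F}$. As $F$ may be enlarged, we can take it to depend only on $(r,s)$. Put $\gamma=\gamma_\Pi\otimes\Omega_p$.

On $Y_H$ we have $Q=Q'\oplus\langle e_2\rangle$, with $Q'=\nu\otimes\xi^{-1}$. Projecting $\Sym^NQ$ to $Q'^{\,s}\otimes\langle e_2\rangle^{N-s}$ gives an $H$-equivariant map $\mathsf W\to\xi^{n-1}\otimes\bar\mu^r\mu^s$. Composing with $\bar\mu^r\mu^s\cong\eta^{-1}$ and with $\Omega_p$, we get a map
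\[ \br_\eta:\iota_t^*\cW\to\omega^{1-n}. \]
By (P1) it is a map of coherent sheaves. Define
\[ I_t=\tr\left({}_c\cE_{n+1}(\phi)\cdot\br_\eta(\iota_t^*\tilde v)\right)\in F, \]
where $\tr$ is the trace of Serre duality on the compactification of $Y_t$.

\begin{theorem}\label{thm:congruence}
There is a constant $\kappa\ne0$, depending only on $a$, $b$ and $s$, such that
\[ \langle\exp^*\pr_{\Pi,v_\fm}(\mathbf z),\gamma\rangle=\kappa\lim_{t\to\infty}\alpha_p^{-t}I_t. \]
\end{theorem}

\begin{proof}
Both sides are linear in $\tilde v$. After scaling, we may assume that $\tilde v$ comes from $H^1_Z(U,\cW^+)$, and that the integral class $\Theta=\Omega_p\cdot\theta\cup\tilde v$ satisfies $\cU_p\Theta=\alpha_p\Theta$. Fix $m$, and take $t$ large. We write $\approx$ for a congruence modulo $p^m$ which holds after multiplying both sides by a power of $p$ independent of $m$ and $t$.

\emph{Step 1: restriction to the curve.} By (G) and Proposition \ref{prop:lift}(ii), the element $\tr(\mathbf z\cup\Theta)\in H^1(\Gamma_F,\Cp)$ is $\pm\pr_{\Pi,v_\fm}(\mathbf z)\cup\gamma$. Since $\alpha_p$ is a unit, Proposition \ref{prop:class}, (P3) and the projection formula give
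\begin{equation}\label{eq:step1}
 \tr(\mathbf z\cup\Theta)\approx\alpha_p^{-t}\tr\left(\EI(f_0)\cup d(\iota_t^*\Theta)\right).
\end{equation}
The class $d(\iota_t^*\Theta)$ has support in $\iota_t^{-1}Z$. So we need only compute the two factors on $U_t=\iota_t^{-1}U$. This set lies over the good reduction locus of $Y_\circ$, which is quasi-compact and independent of $t$.

\emph{Step 2: the Hodge--Tate period on $U_t$.} On $Y_H$ we have $\xi=(\xi_1:0:\xi_3)$, and
\[ g_t^{-1}\xi=\left(p^{-2t}(\xi_1-\bar\epsilon\xi_3):-p^{-t}\xi_3:\xi_3\right). \]
By Proposition \ref{prop:lift}(iii), the line $\xi$ is spanned above $U_t$ by
\begin{equation}\label{eq:period}
 \xi^{(0)}=(\bar\epsilon+p^ty)e_1+e_3,\qquad y\in\hO^+.
\end{equation}
We trivialise $\omega$ at infinite level by the dual basis, and write $\omega^+$ for the lattice it spans. Modulo $p^t$ we then have $\HT=\bar\lambda$ and $\partial\lambda=\pm\delta$, and $H_t$ acts on $\xi^{(0)}$ through $\bar z$. Since $\sL$ is given by $z\bar z^{-n}$, matching bases at infinite level defines an isomorphism on $U_t$
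\begin{equation}\label{eq:iso}
 \sL(1)\otimes\cO^+\cong(\omega^+)^{n+1}/p^m.
\end{equation}
We use it for the first factor of \eqref{eq:step1}, and its dual for the second.

\emph{Step 3: the Eisenstein factor.} At infinite level, consider the analytic function $f_1=\log\lambda\cdot\HT^n$. We have $\partial f_1\equiv\pm\delta f_0\bmod p^t$. By Lemma \ref{lem:Ht}(c), changing the trivialisation of $T$ by $h\in H_t$ changes $f_1$ by $\pm\log z(h)\cdot\HT^n$, up to a function of norm at most $|p^t|$. By Proposition \ref{prop:primitive}, the $0$-cochain $\Psi_\varrho(f_1)$ is bounded independently of $t$, and its coboundary gives the relation
\begin{equation}\label{eq:step3}
 \delta\cdot\EI(f_0)\approx\pm\log z\cdot{}_c\cE_{n+1}(\phi)\qquad\text{in }H^1(U_t,(\omega^+)^{n+1}/p^m).
\end{equation}
The class $\log z=\log\bar\mu$ is pulled back from $H^1(\Gamma_F,\cO_F)$. Since $\bar\mu$ has Hodge--Tate weight $-1$, its image in $H^1(\Gamma_F,\Cp)$ is $-\log\cyc$.

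\emph{Step 4: the cuspidal factor.} The pullback by $\iota_t$ of the standard lattice in $V^{1,0}$ has the basis
\[ e_1'=p^{2t}e_1,\qquad e_2'=p^t(\delta e_1+e_2),\qquad e_3'=\epsilon e_1+e_2+e_3. \]
In this lattice $\xi$ is spanned by the primitive vector $\xi^{(t)}=p^t\xi^{(0)}=ye_1'-e_2'+p^te_3'$. Modulo $p^m$, the flag $\langle e'_1\rangle\subset\langle e_1',e_2'\rangle$ is stable under $H_t$, and $\xi^{(t)}$ spans a complement to $e_1'$ in $\langle e'_1,e_2'\rangle$. So the frame $(e_1',\xi^{(t)},e_3')$ reduces the $P$-torsor modulo $p^m$ to a $P'$-torsor on $U_t$. Lemma \ref{lem:kostant} gives
\[ d(\iota_t^*\Theta)\equiv\kappa_0\,\Omega_p\cdot\theta_0\cup d'(\iota_t^*\tilde v)\bmod p^m. \]

We now lift $\theta_0$ and $d'$ to characteristic $0$. Project the lattice along $e_2$. Its image in $\langle e_1,e_3\rangle$ is an $H_t$-stable lattice, with basis $p^t\delta e_1$ and $\epsilon e_1+e_3$. In this lattice $\xi^{(t)}$ is primitive, and the image of $e_1'$ is divisible by $p^t$. Its Hodge--Tate sequence is an integral model
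\[ \theta_H\in H^1(U_t,p^t(\omega^+)^{-2}(1)) \]
of \eqref{eq:HT}, and the projection identifies its reduction with $\theta_0$. Under this identification $\xi^{(t)}$ corresponds to $p^t\xi^{(0)}$, and $e_3'$ corresponds to $\delta e_1\in Q'$.

Next, \eqref{eq:period} gives the following identities in $Q$:
\[ e_1'=p^{2t}e_1,\qquad e_3'=(\delta-p^ty)e_1+e_2,\qquad e_1'\wedge e_3'=p^{2t}e_1\wedge e_2. \]
As $\nu(g_t)=p^{2t}$, the factors $(\det Q)^{-b}$ and $\nu^b$ of $\mathsf W$ contribute cancelling powers of $p$. The factor $\xi^{-1}$ contributes $p^{-t}$. So $\br_\eta$ maps $\iota_t^*\cW^+$ into $p^{-t}(\omega^+)^{1-n}$, and in our bases $p^t\br_\eta\equiv\binom Ns\delta^s\,\Omega_pd'\bmod p^t$.

The powers $p^t$ and $p^{-t}$ cancel. Thus $\theta_H\cup\br_\eta(\iota_t^*\tilde v)$ has coefficients in $(\omega^+)^{-n-1}(1)$, and under the dual of \eqref{eq:iso} we have
\begin{equation}\label{eq:step4}
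 \tbinom Ns\delta^{s-1}\cdot d(\iota_t^*\Theta)\approx\pm\kappa_0\cdot\theta_H\cup\br_\eta(\iota_t^*\tilde v).
\end{equation}

\emph{Step 5: conclusion.} Insert \eqref{eq:step3} and \eqref{eq:step4} in \eqref{eq:step1}. The class $\theta_H\cup{}_c\cE_{n+1}(\phi)\br_\eta(\iota_t^*\tilde v)$ has coefficients in $\hO^+(1)$, up to a denominator independent of $t$. Its trace is $\pm I_t$, by \eqref{eq:trace}. Hence
\[ \tr(\mathbf z\cup\Theta)\approx\kappa\,\alpha_p^{-t}I_t\cdot\log z,\qquad\kappa=\pm\kappa_0\tbinom Ns^{-1}\delta^{-s}. \]
By Tate's theorem, $H^1(\Gamma_F,\cO_{\Cp})$ is free of rank one over $\cO_F$ up to torsion of finite exponent. Letting $m\to\infty$ proves the theorem.
\end{proof}

\subsection{The global integral}

Write $\mathcal M(\eta,\sigma)=\prod_{w\mid\fm}R_w(\eta)\prod_{\fp\mid p}R_\fp(\eta|\cdot|^\sigma)\cdot L^{S\fm}(\Pi\otimes\eta,\sigma)$. This is an entire function of $\sigma$.

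\begin{proposition}\label{prop:global}
There is a meromorphic function $\mathcal G(\sigma)$ without zeros, depending on $(r,s)$ but not on $\fm$, $\eta$ or $t$, such that $\mathcal G(\sigma)\mathcal M(\eta,\sigma)$ is holomorphic at $0$ and
\[ \vol(H^p)\,\alpha_p^{-t}I_t=(c^2-c^{1-n}\zeta_\eta)\cdot\mathcal G(\sigma)\mathcal M(\eta,\sigma)\big|_{\sigma=0}. \]
\end{proposition}

\begin{proof}
By Proposition \ref{prop:lift}(i), $I_t$ is an algebraic cup product which depends only on $v_\fm$. So we may compute it over $\CC$. The trivialisation of $\bar\mu^r\mu^s$ used in $\br_\eta$ is a Hecke eigenvector, so it is multiplication by a constant multiple of the automorphic form $\eta\circ\mu$. Changing $\eta$ by a finite-order character $\chi$ multiplies it by $\chi\circ\mu$. The constant therefore depends only on $(r,s)$.

The class $v_\fm$ is represented by a cuspidal $(0,1)$-form, which takes values in the Cartan component of the tensor product of the cotangent space with $\mathsf W$. Restricting it to $Y_H$ and projecting to a weight line of $\mathsf W$ picks out a weight vector $\varphi_\infty$ in the minimal $K$-type of $\pi_\infty$. This vector is non-zero, since the Cartan product of non-zero vectors is non-zero. Put $\varphi=\varphi_\infty\otimes g_tv_\fm$.

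Let $\Phi=\Phi_\infty\otimes\phi$, where $\Phi_\infty=(x_1\pm ix_2)^{n+1}e^{-\pi(x_1^2+x_2^2)}$ with the sign determined by the complex structure. The series $\cE_{n+1}(\phi)$ is the Godement--Siegel Eisenstein series of $\Phi$ at the point $(1-n)/2$; see \cite[\S7]{LPSZ}. The Serre duality pairing with a cuspidal class is given by integration \cite[\S3]{Harris}. So $\vol(H^pH_t)I_t$ is a fixed non-zero multiple of $(c^2-c^{1-n}\zeta_\eta)I(0)$, where
\[ I(\sigma)=\int_{H(\QQ)\backslash H(\AA)}\varphi(h)\eta(\mu(h))\sum_{0\ne x\in\QQ^2}\Phi(xh)\,|\nu(h)|^\sigma\dd h. \]
This integral converges for $\operatorname{Re}\sigma\gg0$, and continues to an entire function. The evaluation point is $\sigma=0$ because the normalised cup product is an $H(\Af)$-invariant pairing between Schwartz functions and $\pif\otimes(\eta\circ\mu)$. The root of unity $\zeta_\eta$ is the value of the central character of this representation at the element of $\hat\ZZ^\times$ defined by $c$.

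We unfold as in \cite{GPS}. The group $H(\QQ)$ is transitive on $\QQ^2-\{0\}$, with stabiliser $N_H(\QQ)\rt(E^\times)$. The constant term of $\varphi$ along $N_H$ is $\sum_{z\in E^\times}W_\varphi(\rt(z)\,\cdot)$. Hence $I(\sigma)$ is a fixed multiple of $\fz_\infty\prod_\ell\fz_\ell$. The finite factors were computed in \S\ref{sect:zeta}. Their product is a fixed multiple of $\alpha_p^t\vol(H_t)\mathcal M(\eta,\sigma)$.

The integrand of $\fz_\infty$ is invariant under the maximal compact subgroup. By the Iwasawa decomposition, $\fz_\infty$ is the product of the Mellin transforms of $\Phi_\infty(0,y)$ and $W_{\varphi_\infty}(\rt(y))$. Koseki and Oda \cite[\S\S4--5]{KO} show that, for each non-zero weight vector of the minimal $K$-type, the latter function is a non-zero multiple of $y^AK_B(Cy)$, with $K_B$ a Bessel function and $C>0$. So $\fz_\infty$ is a product of three Gamma functions and an exponential, and has no zeros.
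\end{proof}

\subsection{Proofs of the main theorems}\label{sect:proofs}

\begin{lemma}\label{lem:nonzero}
Each component of $\Spec\Lambda_\fm[1/p]$ contains a character $\eta$ of type $(r,s)$ with $\mathcal M(\eta,0)\ne0$.
\end{lemma}

\begin{proof}
The component contains some $\eta_0$ of type $(r,s)$. It then contains $\eta=\eta_0\chi$, for every finite-order character $\chi$ of the $\Zp^2$-extension of $E$. If $\chi$ is sufficiently ramified at each prime above $p$, then no factor $R_w(\eta)$ vanishes.

If $n=0$, we apply Proposition \ref{prop:central} to the unitary twist of $\Pi\otimes\eta_0$. By temperedness, removing Euler factors does not create a zero at the centre.

If $n\ge1$, the completed $L$-function is non-zero at $0$, by the functional equation and \cite{JS}. Its Gamma factor is $\Gamma_\CC(\sigma+a+2)\Gamma_\CC(\sigma+1)\Gamma_\CC(\sigma+s+1)$, which is finite at $0$. So $L(\Pi\otimes\eta,0)\ne0$. The omitted Euler factors do not vanish once $\chi(w)$ has large order at each omitted prime $w$. This can be arranged, because Frobenius elements have infinite order in the $\Zp^2$-extension.
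\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Lemma \ref{lem:nonzero} and Proposition \ref{prop:global}, $\mathcal G$ has no pole at $0$. Combining Proposition \ref{prop:class}, Theorem \ref{thm:congruence} and Proposition \ref{prop:global}, we get
\[ \langle\exp^*\bc_{\fm,\eta},\gamma\rangle=\kappa\,\mathcal G(0)\,(c^2-c^{1-n}\zeta_\eta)\,\mathcal M(\eta,0). \]
The factor involving $c$ is non-zero, since $c>1$ and $n\ge0$. By Lemma \ref{lem:nonzero} the right side is non-zero for some $\eta$, so $\gamma\ne0$. We take $\gamma_{r,s}=\gamma/(\kappa\mathcal G(0))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The representation $V$ is irreducible and has distinct Hodge--Tate weights, so it is absolutely irreducible. Hence $H^0(E,V^*\otimes\eta^{-1})=0$ for all $\eta$. The Iwasawa cohomology with restricted ramification is computed by a perfect complex, compatibly with specialisation. Over $\Lambda_\fm[1/p]$ it can therefore be represented by projective modules in degrees $\ge1$. So $\bc_\fm^\Pi$ is a section of a vector bundle, and $\bc_{\fm,\eta}=0$ exactly when this section vanishes at $\eta$. This is a closed condition. By Theorem \ref{thmB} and Lemma \ref{lem:nonzero}, it fails somewhere on each component.
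\end{proof}

\subsection{Concluding remarks}

\begin{remark}
Suppose that $p$ splits. The characters of any one type are Zariski-dense. So Theorem \ref{thmB} determines, up to scalars, the two motivic $p$-adic $L$-functions of \cite[\S12.4]{LSZ}. It shows that they interpolate complex $L$-values, and that they are non-zero on every component.
\end{remark}

\begin{remark}
The twists with $a+1<r\le a+b+1$ and $0\le s\le b$ are also critical, as are their conjugates. For these the middle Hodge--Tate weight is negative, so coefficients in $\hO$ do not detect the dual exponential. One would need a version of Theorem \ref{thm:congruence} with de Rham period sheaves, which we have not proved.
\end{remark}

\appendix
\section{Non-vanishing of central values}

\subsection{The statement}

Let $\Gamma\cong\Zp^2$ be the Galois group of the $\Zp^2$-extension of $E$. Let $\Pi_1$ be a unitary, everywhere tempered, cuspidal representation of $\GL_3/E$. Suppose that it is unramified above $p$ up to twisting by a character $\eta_0$ of $(E\otimes\Qp)^\times$. Let $t=2h$ be large, and put $Q=p^{2t}$. Fix a character of $(1+p^{t-1}\cO_p)/(1+p^t\cO_p)$ which is non-trivial at each prime above $p$. Let $\mathbf E$ denote the average over its extensions $\chi$ to $\Gamma$.

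\begin{proposition}\label{prop:central}
We have $\mathbf E\,L(\Pi_1\otimes\chi,\frac12)\to1$ as $t\to\infty$.
\end{proposition}

Over $\QQ$, Luo \cite{Luo} proved non-vanishing by averaging over many moduli. We have only one modulus, and the trivial bounds just fail. We gain the missing factor using the methods of Shiu \cite{Shiu}, and of K\'atai \cite{Katai} and Bourgain--Sarnak--Ziegler \cite{BSZ}.

The notation below is local to the appendix. All ideals are prime to $p$, and $\fl$ denotes a prime ideal. Let $\lambda(\fa)$ be the coefficients of $L(\Pi_1,\sigma)$. Temperedness and Rankin--Selberg theory give
\begin{equation}\label{eq:RS}
 |\lambda(\fl^i)|\le\tbinom{i+2}2,\qquad\sum_{\Nm\fa\le X}|\lambda(\fa)|^2\ll X,\qquad\sum_{\Nm\fl\le X}\frac{|\lambda(\fl)|^2}{\Nm\fl}\le\log\log X+O(1).
\end{equation}
The conductor of $\Pi_1\otimes\chi$ is a fixed multiple of $Q^3$. For $B\ge1$, the approximate functional equation \cite[Theorem 5.3]{IK} writes our average as $S_1+S_2$, where
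\[
 S_1=\sum_\fa\frac{\lambda(\fa)\,\mathbf E\chi(\fa)}{\sqrt{\Nm\fa}}V_1\Big(\frac{B\Nm\fa}{Q^2}\Big),\qquad
 S_2=\sum_\fa\frac{\overline{\lambda(\fa)}K(\fa)}{\sqrt{Q\Nm\fa}}V_2\Big(\frac{\Nm\fa}{BQ}\Big).
\]
Here $K(\fa)=Q^{1/2}\,\mathbf E\,\varepsilon(\chi)\bar\chi(\fa)$, with $\varepsilon(\chi)$ the root number. The $V_i$ are fixed smooth functions, which tend to $1$ at $0$ and decay rapidly at $\infty$. We shall show that $S_1=1+O(B^{-1/2})+o(1)$ and $S_2=o(1)$, for fixed $B$. Letting $B\to\infty$ then proves the proposition.

\subsection{The first sum}

Counting lattice points shows that a ray class modulo $p^{t-1}$ contains
\begin{equation}\label{eq:count}
 \frac{\kappa_EX}{Q\Nm\mathfrak d}+O\Big(1+\sqrt{X/(Q\Nm\mathfrak d)}\Big)
\end{equation}
multiples of $\mathfrak d$ of norm at most $X$. The constant $\kappa_E$ depends only on $E$ and $p$.

\begin{lemma}\label{lem:shiu}
If $X\ge Q^{3/2}$, the sum of $|\lambda(\fa)|$ over the ideals of norm at most $X$ in a ray class modulo $p^{t-1}$ is $O(X/Q)$.
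\end{lemma}

\begin{proof}
Let $f$ be multiplicative, with $f(\fl)=\frac12(1+|\lambda(\fl)|^2)$ and $f(\fl^i)=\binom{i+2}2$ for $i\ge2$. Then $|\lambda|\le f$ and $f(\fb\fl)\le12f(\fb)$. Put $z=X^{1/100}$. List the prime factors of $\fa$ by increasing norm, with multiplicity. Write $\fa=\fb\fc$, where $\fb$ is the longest initial product of norm at most $z$. Let $y$ be the least norm of a prime factor of $\fc$, or $\infty$ if $\fc=1$. By \eqref{eq:count} and Selberg's sieve, for $2\le y_0\le z$ the number of $\fa$ with given $\fb$ and with $y\ge y_0$ is $O(X/(Q\Nm\fb\log y_0))$.

If $y>z^{1/2}$, then $f(\fa)\ll f(\fb)$. By \eqref{eq:RS} we have $\sum_{\Nm\fb\le z}f(\fb)/\Nm\fb\ll\log z$, so these terms contribute $O(X/Q)$. In all remaining cases $\Nm\fb>z^{1/2}$.

If $y\le\log^2X$, then the sum of $1/\Nm\fb$ over the possible $\fb$ is at most
\[ z^{-1/8}\prod_{\Nm\fl\le\log^2X}(1-\Nm\fl^{-3/4})^{-1}=z^{-1/8+o(1)}. \]
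As $f(\fa)\le X^{o(1)}$, these terms are negligible.

Finally, suppose that $y>\log^2X$ and $z^{1/(j+1)}<y\le z^{1/j}$, with $j\ge2$. Then $\fc$ has at most $100(j+1)$ prime factors. Fix a large $A$, and put $\rho=Aj/\log z$, so $\rho\le\frac14$ for large $X$. By \eqref{eq:RS},
\[ \sum_\fb\frac{f(\fb)}{\Nm\fb}\le z^{-\rho/2}\prod_{\Nm\fl\le z^{1/j}}\sum_{i\ge0}f(\fl^i)\Nm\fl^{i(\rho-1)}\ll_Ae^{-Aj/2}\log z. \]
These terms contribute $O_A\left((j+1)12^{100(j+1)}e^{-Aj/2}X/Q\right)$, which is summable over $j$ if $A$ is large enough.
\end{proof}

The average $\mathbf E\chi(\fa)$ vanishes unless $\fa$ is trivial in $\Gamma/(1+p^{t-1}\cO_p)$. This confines $\fa$ to $O(1)$ ray classes modulo $p^{t-1}$. The group of ideals prime to $p$ injects into $\Gamma$, because $\cO^\times$ is finite. So each fixed $\fa\ne1$ is excluded for large $t$.

The ideal $\fa=1$ contributes $1+o(1)$ to $S_1$. By \eqref{eq:count} and the bound $\lambda(\fa)\ll\Nm\fa^{1/100}$, the other ideals of norm at most $Q^{3/2}$ contribute $o(1)$. By Lemma \ref{lem:shiu} and a dyadic decomposition, the rest contribute $O(B^{-1/2})$.

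\subsection{The dual sum}

\begin{lemma}\label{lem:corr}
The function $K$ is bounded uniformly in $t$. If $\fl\ne\fl'$ are fixed and $w\in C_c^\infty(\mathbf R_{>0})$, then
\[ \sum_\fb K(\fl\fb)\overline{K(\fl'\fb)}\,w(\Nm\fb/Q)=o(Q). \]
\end{lemma}

\begin{proof}
The root number is the product of a constant of modulus $1$, the value of $\chi$ at an element of $\Gamma$ independent of $\chi$, and the cube of the normalised Gauss sum of $\eta_0\chi$ modulo $p^t$. By orthogonality,
\[ K(\fa)=\sum_{\beta\in(\cO/p^t)^\times}C(\beta,\fa)\Kl(\beta),\qquad\Kl(\beta)=Q^{-1}\sum_{xyz=\beta}\psi\Big(\frac{x+y+z}{p^t}\Big). \]
Here $|C|\le1$ and $C(\alpha\beta,\alpha\fa)=\bar\eta_0(\alpha)C(\beta,\fa)$. Moreover, $C(\beta,\fa)\ne0$ fixes the class of $\beta\fa$ in $\Gamma/(1+p^{t-1}\cO_p)$, so it allows only $O(1)$ values of $\beta$. Summing first over $x$ and $y$ in cosets of $1+p^h\cO_p$ gives
\begin{equation}\label{eq:Kl}
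 \Kl(\beta)=\sum_{x\bmod p^h,\ x^3\equiv\beta\ (p^h)}\psi\Big(\frac{2x+\beta x^{-2}}{p^t}\Big).
\end{equation}
This has $O(1)$ terms, so $K$ is bounded.

Split the correlation sum into ideal classes, and write $\fb=\alpha\fb_0$ with $\alpha$ in a fixed lattice. It suffices to treat the weighted sum of $\Kl(\alpha\beta)\overline{\Kl(\alpha\beta')}$. As $\fl\ne\fl'$ in $\Gamma$, we have $\beta'/\beta\not\equiv1\bmod p^{c_0}$, for some $c_0$ independent of $t$.

Write $\alpha=\alpha_0+p^h\alpha_1$. By \eqref{eq:Kl}, the summand is a sum of $O(1)$ multiples of linear phases $\psi(\alpha_1\vartheta/p^h)$. Here
\[ \vartheta=\beta x^{-2}(1-\rho),\qquad x^3\equiv\alpha_0\beta,\qquad\rho^3\equiv\beta'/\beta\bmod p^h. \]
For any $R\ge1$, Poisson summation bounds the sum over $\alpha_1$ by $O(Q^{1/2}/R)$, unless $\vartheta$ lies in a set of $O(R^2)$ classes modulo $p^h$.

There are $O(1)$ choices of $\rho$. For each of them, $1-\rho$ has valuation less than $c_0$ at some $\fp\mid p$. So a given $\vartheta$ leaves $O(1)$ possibilities for $\alpha_0$ modulo $\fp^{h-c_0}$. The exceptional $\alpha_0$ thus form a proportion $o(1)$ of the $Q^{1/2}$ classes. The whole sum is $O(Q/R)+o(Q)$, and $R$ was arbitrary.
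\end{proof}

By \eqref{eq:RS}, the terms of $S_2$ with $\Nm\fa/Q$ outside $[R^{-1},R]$ contribute $O_B(R^{-1/2})$. So it is enough to prove that
\[ S_3=\sum_\fa\overline{\lambda(\fa)}K(\fa)w(\Nm\fa/Q)=o(Q) \]
for each fixed $w\in C_c^\infty(\mathbf R_{>0})$.

Let $\mathcal P$ be a finite set of primes with $M=\sum_{\fl\in\mathcal P}1/\Nm\fl\ge1$. The number of $\fl\in\mathcal P$ dividing $\fa$ has mean $M+o(1)$ and variance $O(M)$. By Cauchy--Schwarz and \eqref{eq:RS},
\[ MS_3=\sum_{\fl\in\mathcal P}\sum_\fb\overline{\lambda(\fl)\lambda(\fb)}\,K(\fl\fb)\,w(\Nm(\fl\fb)/Q)+O(QM^{1/2}). \]
Here we have replaced $\lambda(\fl\fb)$ by $\lambda(\fl)\lambda(\fb)$. This affects only the terms with $\fl\mid\fb$, which contribute $O(Q)$.

Group the primes into blocks $2^i\le\Nm\fl<2^{i+1}$, and apply Cauchy--Schwarz in $\fb$ to each block. By Lemma \ref{lem:corr}, a block with $k_i$ primes contributes $O(2^{-i}k_i^{1/2}Q)+o(Q)$. Since $k_i\ll2^i$, the blocks contribute $O(Q)$ in total for large $t$, with a constant independent of $\mathcal P$. Thus $\limsup|S_3|/Q\ll M^{-1/2}$. As $M$ can be arbitrarily large, $S_3=o(Q)$. This completes the proof of Proposition \ref{prop:central}.\qed

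\begin{thebibliography}{LPSZ21}

\bibitem[BSZ13]{BSZ} J.~Bourgain, P.~Sarnak and T.~Ziegler, \emph{Disjointness of Moebius from horocycle flows}, From Fourier analysis and number theory to Radon transforms and geometry, Springer, 2013, 67--83.

\bibitem[BP21]{BP} G.~Boxer and V.~Pilloni, \emph{Higher Coleman theory}, arXiv:2110.10251.

\bibitem[BSV26]{BSV} A.~Burungale and M.~Sangiovanni Vincentelli, \emph{Theta classes on modular curves and Euler systems II: A rank-zero $p$-adic Gross--Zagier formula and applications}, arXiv:2612.04472.

\bibitem[CFL24]{CFL} L.~Cai, Y.~Fan and S.~Lai, \emph{Euler systems and relative Satake isomorphism}, arXiv:2410.18392.

\bibitem[CS17]{CS} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. \textbf{186} (2017), 649--766.

\bibitem[Col04]{Colmez} P.~Colmez, \emph{La conjecture de Birch et Swinnerton-Dyer $p$-adique}, Ast\'erisque \textbf{294} (2004), 251--319.

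\bibitem[Fal87]{Faltings} G.~Faltings, \emph{Hodge--Tate structures and modular forms}, Math. Ann. \textbf{278} (1987), 133--149.

\bibitem[GPS84]{GPS} S.~Gelbart and I.~Piatetski-Shapiro, \emph{Automorphic forms and $L$-functions for the unitary group}, Lecture Notes in Math. 1041, Springer, 1984, 141--184.

\bibitem[GN17]{GN} W.~Goldring and M.-H.~Nicole, \emph{The $\mu$-ordinary Hasse invariant of unitary Shimura varieties}, J. Reine Angew. Math. \textbf{728} (2017), 137--151.

\bibitem[Har90]{Harris} M.~Harris, \emph{Automorphic forms of $\bar\partial$-cohomology type as coherent cohomology classes}, J. Differential Geom. \textbf{32} (1990), 1--63.

\bibitem[IK04]{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem[JS76]{JS} H.~Jacquet and J.~Shalika, \emph{A non-vanishing theorem for zeta functions of $\GL_n$}, Invent. Math. \textbf{38} (1976), 1--16.

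\bibitem[K\'at86]{Katai} I.~K\'atai, \emph{A remark on a theorem of H.~Daboussi}, Acta Math. Hungar. \textbf{47} (1986), 223--225.

\bibitem[Kat93]{Kato93} K.~Kato, \emph{Lectures on the approach to Iwasawa theory for Hasse--Weil $L$-functions via $B_{\mathrm{dR}}$, I}, Lecture Notes in Math. 1553, Springer, 1993, 50--163.

\bibitem[Kat04]{Kato04} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004), 117--290.

\bibitem[Key84]{Keys} D.~Keys, \emph{Principal series representations of special unitary groups over local fields}, Compositio Math. \textbf{51} (1984), 115--130.

\bibitem[KO95]{KO} H.~Koseki and T.~Oda, \emph{Whittaker functions for the large discrete series representations of $SU(2,1)$ and related zeta integrals}, Publ. Res. Inst. Math. Sci. \textbf{31} (1995), 959--999.

\bibitem[LR92]{LR} R.~Langlands and D.~Ramakrishnan (eds.), \emph{The zeta functions of Picard modular surfaces}, CRM, Montr\'eal, 1992.

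\bibitem[LO25]{LO} F.~Lemma and T.~Ochiai, \emph{Kato explicit reciprocity law for Siegel modular forms of weight $(3,3)$}, arXiv:2504.18304.

\bibitem[LPSZ21]{LPSZ} D.~Loeffler, V.~Pilloni, C.~Skinner and S.~L.~Zerbes, \emph{Higher Hida theory and $p$-adic $L$-functions for $\mathrm{GSp}_4$}, Duke Math. J. \textbf{170} (2021), 4033--4121.

\bibitem[LSZ22]{LSZ} D.~Loeffler, C.~Skinner and S.~L.~Zerbes, \emph{An Euler system for $\mathrm{GU}(2,1)$}, Math. Ann. \textbf{382} (2022), 1091--1141; arXiv:2010.10946.

\bibitem[Luo05]{Luo} W.~Luo, \emph{Nonvanishing of $L$-functions for $\GL(n,\AA_\QQ)$}, Duke Math. J. \textbf{128} (2005), 199--207.

\bibitem[Man24]{Man2} M.~Manji, \emph{Iwasawa theory for $\mathrm{GU}(2,1)$ at inert primes}, arXiv:2409.05664.

\bibitem[Man25]{Man1} M.~Manji, \emph{Euler systems and Selmer bounds for $\mathrm{GU}(2,1)$}, Q. J. Math. \textbf{76} (2025); arXiv:2208.01102.

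\bibitem[Pan22]{Pan} L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi \textbf{10} (2022), e7.

\bibitem[PS18]{PS} A.~Pollack and S.~Shah, \emph{A class number formula for Picard modular surfaces}, arXiv:1801.07383.

\bibitem[RC21]{RC} J.~E.~Rodr\'iguez Camargo, \emph{$p$-adic Eichler--Shimura maps for the modular curve}, arXiv:2102.13099.

\bibitem[Sch98]{Scholl} A.~J.~Scholl, \emph{An introduction to Kato's Euler systems}, Galois representations in arithmetic algebraic geometry, Cambridge Univ. Press, 1998, 379--460.

\bibitem[Sch13a]{Sch} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi \textbf{1} (2013), e1.

\bibitem[Sch13b]{Survey} P.~Scholze, \emph{Perfectoid spaces: a survey}, Current developments in mathematics 2012, Int. Press, 2013, 193--227.

\bibitem[Shi25]{Shi} L.~Shi, \emph{On higher regulators of Picard modular surfaces}, arXiv:2510.08708.

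\bibitem[Shiu80]{Shiu} P.~Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. \textbf{313} (1980), 161--170.

\end{thebibliography}
\end{document}
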